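\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\bl{\rule[-1mm]{2.4mm}{2.4mm}}
\def\En{{\cal E}}
\def\Gv{\Gamma_{\rm v}}
\DeclareMathOperator{\arsinh}{arsinh}

\newtheorem{thrm}{\bf Theorem}
\newtheorem{crl}{\bf Corollary}
\newtheorem{lmm}{\bf Lemma}
\newtheorem{dfn}{\bf Definition}
\newtheorem{rmk}{\bf Remark}
\newtheorem{xmpl}{\bf Example}
\numberwithin{rmk}{section}
\numberwithin{lmm}{section}
\numberwithin{xmpl}{section}

\begin{document}

\title{Hyperelliptic graphs and the house of an algebraic integer:\\
the reciprocal case of the Lind--Boyd conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\small
We prove that a reciprocal algebraic integer of degree $n$, other than a root of unity,
has a conjugate of modulus at least $((\sqrt{17}-1)/2)^{1/n}$. This settles the Lind--Boyd conjecture
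for reciprocal numbers. The proof estimates the capacity of the planar graph of a real hyperelliptic curve
by a patchwork of width functions of model curves. Together with a new bound for nonreciprocal numbers,
it raises the constant in the Schinzel--Zassenhaus inequality from $2^{1/4}=1.189\dots$ to $1.474$.
The conjectured optimum is $1.524\dots$}

\section{Introduction}
The house $R(\alpha)$ of an algebraic integer $\alpha$ is the largest modulus of its conjugates.
By Kronecker's theorem it exceeds $1$ unless $\alpha$ is zero or a root of unity.
Schinzel and Zassenhaus \cite{SZ} asked whether $R(\alpha)^n$, $n=\deg\alpha$, stays away from $1$.
Dobrowolski \cite{Dob} came within logarithmic factors of the answer, and Dimitrov \cite{Dim} proved that
$R(\alpha)^n\ge2^{1/4}$. The best constant is unknown. The conjecture of Lind and Boyd \cite{Boyd} gives it as
$\theta^{3/2}=1.5247\dots$, where $\theta=1.3247\dots$ is the real root of $x^3-x-1$.
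Boyd also conjectured that in every degree the smallest house belongs to a nonreciprocal number,
that is, to one which is not conjugate to its inverse. Computations supporting both statements are in \cite{Boyd,RW}.

The two classes of numbers behave differently. For nonreciprocal ones a positive answer goes back to Cassels \cite{Cas}.
Smyth's theorem \cite{Sm} gives the constant $\theta$, and Dubickas \cite{Dub} obtained $e^{0.3096}=1.36\dots$ for large $n$.
For reciprocal numbers, as in Lehmer's problem, these methods say nothing. The closest result to ours is due to
Pritsker \cite{Pri}, who refined Dimitrov's argument and got the constant $(1+\sqrt2)^{1/2}=1.5537\dots$ for reciprocal
numbers \emph{with no conjugates on the unit circle}. Without this restriction we know of no bound better than $2^{1/4}$.
Here we obtain the constant $1.5615\dots$ for all reciprocal numbers and $1.474$ for the others.

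Dimitrov's proof rests on a square root of a polynomial, hence on a real hyperelliptic curve. We describe this curve in the terms that
Bogatyrev \cite{B,BBook} applies to the period mapping: by the width function of its real normalized
differential and by a weighted planar graph.
Arithmetic forces the graph of Dimitrov's curve to have capacity at least $1$. For the opposite estimate we cut the width functions of
model curves into patches, one for each edge, and attach the patches to an arbitrary tree through the branch points.
Every patch has its own cost, so the resulting bound is linear in the numbers of edges of each kind.
This is what allows conjugates on and off the unit circle to be treated together.

Sect.~2 introduces the curve and states the results. In Sect.~3 we recall its graph and give two tests for the capacity, one
arithmetic and one variational. The patchwork is built in Sect.~4, where the reciprocal case is completed.
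Sect.~5 deals with nonreciprocal numbers by a separate argument.

\section{Setting the problem}
\subsection{The conjectured constant}
Throughout, $\alpha$ is a nonzero algebraic integer of degree $n$ which is not a root of unity,
$P(x)=\prod_{j=1}^n(x-\alpha_j)$ is its minimal polynomial and $R=R(\alpha)>1$.
The Mahler measure $\mu(\alpha)$ is the product of those $|\alpha_j|$ which exceed $1$.
Smyth's theorem \cite{Sm} states that $\mu(\alpha)\ge\theta$ if $\alpha$ is nonreciprocal.

\begin{xmpl}\label{Cubic}
The polynomial $x^{3k}+x^{2k}-1$ has $2k$ roots of modulus $\theta^{1/(2k)}$ and $k$ roots of modulus $\theta^{-1/k}$.
None of its roots is reciprocal, and the measures of its irreducible factors multiply to $\theta$. By Smyth's theorem it is irreducible.
Its roots satisfy $R^n=\theta^{3/2}$.
\end{xmpl}

\subsection{Dimitrov's curve}
Let $\alpha$ be reciprocal. Then $n=2m$ is even and the set of conjugates is invariant under $x\to1/\bar x$.
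Put $P_k(x):=\prod_j(x-\alpha_j^k)\in\mathbb{Z}[x]$.

\begin{lmm}{\rm\cite{Dim}}\label{Integral}
The Laurent expansion of $\sqrt{P_2P_4}=x^n+\dots$ at infinity has integer coefficients.
\end{lmm}
{\bf Proof.} If $P(x)=A_0(x^2)+xA_1(x^2)$, then $P_2=A_0^2-xA_1^2$. Hence $P_2\equiv P \pmod 2$, and the class of $P_2$ modulo $4$ depends
only on the class of $P$ modulo $2$. Applying this to $P$ and to $P_2$ we get $P_4=P_2+4S$, where $S\in\mathbb{Z}[x]$ and $\deg S<n$.
Now $\sqrt{P_2P_4}=P_2\sqrt{1+4S/P_2}$, where $S/P_2\in x^{-1}\mathbb{Z}[[x^{-1}]]$ and $\sqrt{1+4t}\in\mathbb{Z}[[t]]$. ~~\bl

\medskip
We call a reciprocal $\alpha$ \emph{reduced} if $\alpha^2$ also has degree $n$. Otherwise $\alpha^2$ is a reciprocal number of degree $n/2$
with the same value of $R^{\deg}$. So it is enough to consider reduced numbers.

For a reduced $\alpha$ the polynomial $P_2P_4$ is not a square. Indeed, the roots of $P_2$ are simple. If all of them were roots of $P_4$,
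we would have $P_2=P_4$ and $R^2=R^4$, which is impossible.

\begin{dfn}
For a reduced reciprocal $\alpha$, let $D(x)$ be the product of the distinct monic linear factors which enter $P_2P_4$ with odd multiplicity.
It is a real polynomial of positive even degree. The curve $M(\alpha)$ is given by $w^2=D(x)$.
\end{dfn}

\subsection{Statement of the main results}
\begin{thrm}\label{Main}
Let $\alpha$ be a reciprocal algebraic integer of degree $n$, not a root of unity. Then
$$
R(\alpha)^n\ge\frac{\sqrt{17}-1}2=1.5615\dots>\theta^{3/2}.
$$
\end{thrm}

Comparison with Example \ref{Cubic} gives Boyd's second conjecture in one third of the degrees.

\begin{crl}
If $3$ divides $n$, then every algebraic integer of degree $n$ with the least house greater than $1$ is nonreciprocal.
\end{crl}

\begin{thrm}\label{All}
Every nonzero algebraic integer of degree $n$, not a root of unity, satisfies $R(\alpha)^n>1.474$.
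\end{thrm}

\begin{rmk}
We do not prove the Lind--Boyd conjecture for nonreciprocal numbers. If $\nu$ conjugates lie outside the unit circle, then $\mu(\alpha)\le R^\nu$.
So, by Theorem \ref{Main} and Smyth's theorem, a counterexample would have to be a nonreciprocal number with $\nu>2n/3$.
\end{rmk}

\section{The graph of a curve and its capacity}
\subsection{Width function}\label{Width}
We recall the construction from \cite[Sect.~3]{B}; for arbitrary branch points see \cite[Sect.~4]{BG}.
Let $M$ be the curve $w^2=D(x)$, where $D$ is monic, square-free and of degree $2g+2\ge2$. It carries a unique differential
$d\eta=(x^g+\dots)w^{-1}dx$ with purely imaginary periods. The function
$$
h(x,w):={\rm Re}\int_{(e,0)}^{(x,w)}d\eta,\qquad D(e)=0,
$$
is single-valued and harmonic on the finite part of $M$, and $h(x,-w)=-h(x,w)$.
The \emph{width function} $W(x):=|h(x,w)|$ lives on the plane. Its zero set $\Gv$ is the \emph{vertical part} of the graph of $M$.
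It is a finite forest containing all branch points, and its complement is connected. The weight $H$ of a vertical edge is its length in the metric $|d\eta|$,
and the weights add up to $\pi$. In this metric the plane is glued from half-strips $\{{\rm Re}\,\eta>0,\ 0<{\rm Im}\,\eta<H\}$,
two for each vertical edge, with $W={\rm Re}\,\eta$ on each of them.

Thus $W$ is the Green function of the complement of $\Gv$, and
\be\label{Cap}
W(x)=\log|x|-\log C(M)+O(1/|x|),\qquad x\to\infty,
\ee
where $C(M)$ is the logarithmic capacity of $\Gv$.

\subsection{Arithmetic test}
We use the theorem of P\'olya \cite{Pol}. \emph{Let $K$ be a compact set of capacity less than $1$ with connected complement.
A single-valued holomorphic function on $\mathbb{C}\setminus K$ which has at most a pole at infinity, and whose Laurent coefficients there are integers, is rational.}

\begin{lmm}\label{Arith}
$C(M(\alpha))\ge1$ for every reduced reciprocal $\alpha$.
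\end{lmm}
{\bf Proof.} Above each $x\notin\Gv$ there is exactly one point of the curve with $h>0$. These points form a single-valued branch of $w$
outside $\Gv$. The function $\sqrt{P_2P_4}$ is the product of $w$ and a polynomial, so it is single-valued there too.
It is not rational. Apply Lemma \ref{Integral} and P\'olya's theorem. ~~\bl

\subsection{Variational test}
\begin{dfn}
A continuous real function $u\in W^{1,2}_{loc}(\mathbb{C})$ is \emph{admissible} if near infinity
$u-\log|x|={\rm const}+O(|x|^{-1})$ and $\nabla(u-\log|x|)=O(|x|^{-2})$. Its \emph{energy} is
$$
\En(u):=\lim_{r\to\infty}\left(\frac1{2\pi}\int_{|x|<r}|\nabla u|^2dA-2\bar u(r)+\log r\right),
$$
where $dA$ is the area element and $\bar u(r)$ is the mean of $u$ over the circle $|x|=r$.
\end{dfn}

A \emph{star} is a finite union of straight segments issuing from the origin; the segments may overlap.
The next lemma is a form of the minimal capacity property of $\Gv$, which goes back to \cite{NS,St}.

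\begin{lmm}\label{Dirichlet}
$\En(W)=\log C(M)$. If an admissible function $u$ vanishes on a star containing all branch points of $M$, then $\log C(M)\le\En(u)$.
\end{lmm}
{\bf Proof.} The Dirichlet integral of $W$ over $\{W<t\}$ is the total area of the half-strips truncated at ${\rm Re}\,\eta=t$, that is $2\pi t$.
Together with (\ref{Cap}) this gives the first claim.

The complement of the star in the sphere is simply connected and free of branch points, so it lifts to two sheets of $M$.
Put $\tilde u=u$ on the sheet where $h\to+\infty$ at infinity, $\tilde u=-u$ on the other sheet, and $\tilde u=0$ above the star.
The function $\phi:=\tilde u-h$ is continuous and bounded, and has a finite Dirichlet integral. Since $h$ is harmonic, Green's formula on the part of $M$
above $|x|<r$ gives $\int\nabla h\cdot\nabla\phi\,dA=4\pi(\bar u(r)-\bar W(r))+o(1)$. We expand $|\nabla(h+\phi)|^2$, divide by $4\pi$ and obtain
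$$
\En(u)=\En(W)+\frac1{4\pi}\int_M|\nabla\phi|^2dA\ge\En(W).\qquad\bl
$$

\section{Patchwork of width functions}
Fix two numbers $a>b>1$ and put $\rho:=\sqrt{ab}$. We construct admissible functions vanishing on stars whose segments have three different lengths.
Rearranging pieces of an extremal potential is also the principle of Dubinin's dissymmetrization \cite{Dbn}, on which Dimitrov's proof relies.
There all segments are given the same length.

\subsection{Model curves}
For $0<\ell<\rho$ put $\ell':=\rho^2/\ell$ and consider the genus zero curve $w^2=(\xi-\ell)(\xi+\ell')$.
Its graph is the single vertical edge $[-\ell',\ell]$, of capacity $(\ell+\ell')/4$. Its width function $U_\ell$ is given by
$$
\cosh U_\ell(\xi)=\frac{|\xi-\ell|+|\xi+\ell'|}{\ell+\ell'}.
$$
We write $r=|\xi|$ and introduce the radial function $B_0(r):=\arsinh(r/\rho)$ and the Apollonius disc
$$
\Omega_\ell:=\{\xi:\ \ell'|\xi-\ell|<\ell\,|\xi+\ell'|\}.
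$$
Its diameter is the segment $[0,d_\ell]$, where $d_\ell:=2\rho^2/(\ell'-\ell)>2\ell$ increases with $\ell$.

\begin{lmm}\label{Ridge}
1) $U_\ell\le B_0$ in the whole plane, with equality on $\partial\Omega_\ell$.\\
2) For $r\ge d_\ell$ the maximum of $U_\ell$ on the circle $|\xi|=r$ is attained at $\xi=r$.
\end{lmm}
{\bf Proof.} Let $p=|\xi-\ell|$ and $q=|\xi+\ell'|$. Then $\ell'p^2+\ell q^2=(\ell+\ell')(r^2+\rho^2)$, and the Cauchy--Schwarz inequality gives
$$
(p+q)^2\le\left(\frac1{\ell'}+\frac1\ell\right)(\ell'p^2+\ell q^2)=(\ell+\ell')^2\left(1+\frac{r^2}{\rho^2}\right),
$$
with equality when $\ell'p=\ell q$. This is 1). For fixed $r$, the derivative of $p+q$ with respect to $\cos(\arg\xi)$ equals
$r(\ell'/q-\ell/p)$. It is nonnegative outside $\Omega_\ell$, which proves 2). ~~\bl

\medskip
The principal model is the one with $\ell=b$, $\ell'=a$. We define the \emph{background}
$$
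B(r):=\max_{|\xi|=r}U_b(\xi)=
\begin{cases}B_0(r),& r\le d_b=2ab/(a-b),\\ U_b(r),& r\ge d_b,\end{cases}
$$
and regard it also as a radial function on the plane. It is admissible. The function $t(r):=rB'(r)$ satisfies
\be\label{Slope}
t^{-2}=1+\frac{ab}{r^2}\quad(r\le d_b),\qquad\qquad t^{-2}=1+\frac{a-b}r-\frac{ab}{r^2}\quad(r\ge d_b).
\ee
The two expressions agree at $r=d_b$, and each decreases on its range. Therefore $\Delta B=t'(r)/r$ is a nonnegative integrable function.

\subsection{First step: cutting out the patches}
The circle $\partial\Omega_b$ cuts the edge $[-a,b]$ at the origin into a long and a short part. Accordingly we split $B-U_b$ into two patches.
The third patch comes from the model with $\ell=1$. Each patch is extended by zero outside the region shown in Table \ref{Patches}.

\begin{table}[h]
\centering
\begin{tabular}{c|l|l|c}
Patch & Value at $\xi$ & Region & Segment\\
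\hline
$v_a$ & $B(|\xi|)-U_b(-\xi)$ & $-\xi\notin\Omega_b$ & $[0,a]$\\
$v_b$ & $B(|\xi|)-U_b(\xi)$ & $\xi\in\Omega_b$ & $[0,b]$\\
$v_1$ & $B(|\xi|)-U_1(\xi)$ & $\xi\in\Omega_1$ & $[0,1]$
\end{tabular}
\caption{\small The three patches and the segments they are attached to.}
\label{Patches}
\end{table}

Since $d_1<d_b$, we have $B=B_0$ on the closures of both discs. By Lemma \ref{Ridge} every patch $v_\ell$, $\ell\in\{a,b,1\}$, has the following properties.
\begin{itemize}
\item[(P1)] It is continuous, nonnegative and belongs to $W^{1,2}_{loc}$. At infinity $v_\ell=O(r^{-1})$ and $\nabla v_\ell=O(r^{-2})$.
\item[(P2)] It equals $B$ on the segment $[0,\ell]$.
\item[(P3)] It vanishes on the negative half-axis.
\end{itemize}
For $v_a$ the last property uses part 2) of the lemma.

\begin{dfn}
The \emph{cost} of the patch $v_\ell$ is
$\displaystyle e_\ell:=\frac1{2\pi}\int_{\mathbb{C}}\left(|\nabla v_\ell|^2+2v_\ell\,\Delta B\right)dA$.
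\end{dfn}

\subsection{Second step: gluing}
\begin{lmm}\label{Glue}
Let $m\ge1$ be an integer. Let a star consist of segments of lengths $\ell_j^{1/m}$, $\ell_j\in\{a,b,1\}$, in arbitrary directions $\varphi_j$.
There is an admissible function $u$ which vanishes on the star and satisfies
\be\label{Sum}
m\,\En(u)\le\En(B)+\frac1m\sum_je_{\ell_j}.
\ee
\end{lmm}
{\bf Proof.} The map $\xi=(e^{-i\varphi_j}x)^m$ takes the sector $|\arg x-\varphi_j|<\pi/m$ conformally onto the plane cut along the negative half-axis.
Put $V_j(x):=v_{\ell_j}(\xi)/m$ in this sector and $V_j:=0$ outside it. By (P3) this function is continuous. Let
$$
\beta(x):=B(|x|^m)/m,\qquad V:=\max_jV_j,\qquad u:=\beta-V.
$$
The function $u$ is admissible by (P1). We have $V_j\le\beta$ everywhere, because width functions are nonnegative, and $V_j=\beta$ on the $j$-th segment by (P2).
Hence $u$ vanishes on the star.

Since $V\to0$ at infinity, integration by parts gives
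\be\label{Parts}
\En(u)=\En(\beta)+\frac1{2\pi}\int_{\mathbb{C}}\left(|\nabla V|^2+2V\Delta\beta\right)dA.
\ee
A change of variable shows that $\En(\beta)=\En(B)/m$. Almost everywhere $|\nabla V|^2\le\sum_j|\nabla V_j|^2$. Also $V\le\sum_jV_j$ and $\Delta\beta\ge0$.
So the last term of (\ref{Parts}) does not exceed the sum of the same terms written for the $V_j$. By conformal invariance the $j$-th of them equals $e_{\ell_j}/m^2$. ~~\bl

\subsection{Third step: computing the costs}
\begin{lmm}\label{Costs}
The following relations hold:
\begin{align}
\En(B)+e_a+e_b&=\log\frac{a+b}4,\label{C1}\\
e_1&=\frac12\log\left(1+\frac1{ab}\right),\label{C2}\\
\En(B)&\le\log\frac{\sqrt{ab}}4+\frac{(a-b)^4}{32a^2b^2}.\label{C3}
\end{align}
\end{lmm}
{\bf Proof.} 1. Apply the construction of Lemma \ref{Glue} with $m=1$ to the star $[-a,0]\cup[0,b]$. The two patches do not overlap, so (\ref{Sum}) is an equality.
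They glue back to $u=U_b$, whose energy is $\log((a+b)/4)$ by Lemma \ref{Dirichlet}. This is (\ref{C1}).

2. The nonnegative function $B_0-U_1$ vanishes on $\partial\Omega_1$. Hence $U_1$ and $B_0$ have equal values and equal normal derivatives on this circle,
except at the origin. Near the origin both functions are $O(r)$ and have bounded gradients, so this point contributes nothing to Green's formula. We get
$$
2\pi e_1=\int_{\Omega_1}\left(|\nabla v_1|^2-2\nabla v_1\cdot\nabla B_0\right)dA=\int_{\Omega_1}\left(|\nabla U_1|^2-|\nabla B_0|^2\right)dA.
$$
The function $U_1$ is harmonic off its edge and vanishes on it. Therefore
$$
\int_{\Omega_1}|\nabla U_1|^2dA=\oint_{\partial\Omega_1}U_1\,\partial_nU_1\,ds=\oint_{\partial\Omega_1}B_0\,\partial_nB_0\,ds
=\int_{\Omega_1}\left(|\nabla B_0|^2+B_0\Delta B_0\right)dA.
$$
In polar coordinates the disc is $|\arg\xi|<\arccos(r/d_1)$. So $e_1=I(d_1)$, where
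$$
I(d):=\frac1\pi\int_0^dB_0(r)\,\arccos\frac rd\ \frac{\rho^2\,dr}{(r^2+\rho^2)^{3/2}}.
$$
Put $\sigma:=\sqrt{d^2+\rho^2}$. We differentiate in $d$ and integrate by parts, using $B_0'=(r^2+\rho^2)^{-1/2}$:
$$
I'(d)=-\frac{\rho^2}{\pi d\sigma^2}\int_0^dB_0(r)\,\frac{\partial}{\partial r}\sqrt{\frac{d^2-r^2}{r^2+\rho^2}}\ dr
=\frac{\rho^2}{\pi d\sigma^2}\int_0^d\frac{\sqrt{d^2-r^2}}{r^2+\rho^2}\,dr=\frac{\rho(\sigma-\rho)}{2d\sigma^2}.
$$
As $I(0)=0$, it follows that $I(d)=\frac12\log\frac{2\sigma}{\sigma+\rho}$. For $d=d_1=2\rho^2/(\rho^2-1)$ we have
$\sigma=\rho(\rho^2+1)/(\rho^2-1)$, and (\ref{C2}) follows.

3. Directly from the definition,
$$
\En(B_0)=\lim_{r\to\infty}\left(\frac12\log\Bigl(1+\frac{r^2}{\rho^2}\Bigr)-2\arsinh\frac r\rho+\log r\right)=\log\frac\rho4.
$$
Let $t_0:=rB_0'$. The functions $B$ and $B_0$ coincide for $r\le d_b$. For $r\ge d_b$, formula (\ref{Slope}) gives $1\le t^{-2}\le1+(a-b)/r$,
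whence $0\le1-t\le(a-b)/(2r)$. Therefore
$$
\En(B)-\En(B_0)=\int_{d_b}^\infty\left((1-t)^2-(1-t_0)^2\right)\frac{dr}r\le\frac{(a-b)^2}{8d_b^2}=\frac{(a-b)^4}{32a^2b^2}.\qquad\bl
$$

Lemmas \ref{Dirichlet}, \ref{Glue} and \ref{Costs} combine into the following estimate.

\begin{thrm}\label{Geom}
Let $a>b>1$, and let $0\le s\le m$ be integers, $m\ge1$. Suppose that the branch points of $M$ lie on a star made of $s$ segments of length $a^{1/m}$,
$s$ segments of length $b^{1/m}$ and $4(m-s)$ segments of length $1$. Then
\be\label{Linear}
m\log C(M)\le\frac sm\log\frac{a+b}4+\Bigl(1-\frac sm\Bigr)
\left(\log\frac{\sqrt{ab}}4+2\log\Bigl(1+\frac1{ab}\Bigr)+\frac{(a-b)^4}{32a^2b^2}\right).
\ee
\end{thrm}

\begin{xmpl}
For $s=m$ the estimate reads $C(M)^m\le(a+b)/4$, and it is sharp. The curve $w^2=(x^m+a)(x^m-b)$ has the width function $U_b(x^m)/m$.
Its graph is a star with $2m$ equally spaced vertical edges, alternately long and short, and equality holds.
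\end{xmpl}

\subsection{Proof of Theorem \ref{Main}}
Let $b_0:=(\sqrt{17}-1)/2$ be the positive root of $b^2+b=4$, and suppose that $R^n<b_0$. We may assume that $\alpha$ is reduced. Let $n=2m$ and choose
$$
\max(R^n,3/2)\le b<b_0,\qquad a:=b^2,
$$
so that $R^2\le b^{1/m}$ and $R^4\le a^{1/m}$.

Let $s\le m$ conjugates lie outside the unit circle. Each of them, $\alpha_j$, shares its ray with the conjugate $1/\bar\alpha_j$ inside the circle.
The fourth powers of these two conjugates lie on one segment of length $a^{1/m}$ issuing from the origin, and their squares lie on one segment of length $b^{1/m}$.
The remaining $2(m-s)$ conjugates are on the unit circle. Their squares and fourth powers are the ends of $4(m-s)$ unit segments.
So Theorem \ref{Geom} applies to $M(\alpha)$.

The right hand side of (\ref{Linear}) is a convex combination of two numbers. The first is negative because $a+b<4$.
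For the second, note that $\rho^2=b^3$ lies between $3$ and $4$, where $\rho(1+\rho^{-2})^2$ increases with $\rho$. Hence
$$
\frac\rho4\Bigl(1+\frac1{\rho^2}\Bigr)^2<\frac{25}{32},\qquad\qquad \frac{(a-b)^4}{32a^2b^2}=\frac{(b-1)^4}{32b^2}<\frac1{32},
$$
and the second number is less than $\log\frac{25}{32}+\frac1{32}\le-\frac7{32}+\frac1{32}<0$.
Thus $C(M(\alpha))<1$, in contradiction with Lemma \ref{Arith}. ~~\bl

\section{Nonreciprocal numbers}
It remains to prove Theorem \ref{All} for nonreciprocal $\alpha$. We may assume $P(0)=\pm1$, since otherwise $R^n\ge|P(0)|\ge2$.
The polynomials $P$ and $P^*(x):=x^nP(1/x)$ are coprime, and no conjugate lies on the unit circle. Let $\nu\ge1$ conjugates lie outside it.

Cassels \cite{Cas} used the fact that the resultant of $P$ and $P^*$ is a nonzero integer. Smyth \cite{Sm} used the Taylor coefficients of $P/P^*$
and its representation as a ratio of Blaschke products. We collect these coefficients into a matrix and use its whole spectrum.

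\subsection{An integer Toeplitz matrix}
Identify $\mathbb{R}^n$ with the polynomials of degree less than $n$. For a real power series $f$ let $T(f)$ be the matrix of multiplication by $f$ modulo $x^n$.
It is a lower triangular Toeplitz matrix, and $T(f_1f_2)=T(f_1)T(f_2)$. The matrix $T:=T(P/P^*)$ has integer entries and determinant $\pm1$.
Let $y_1,\dots,y_n>0$ be the eigenvalues of $T^tT$. The first two statements below belong to the classical Schur--Cohn theory \cite{Cohn}; we include their short proofs.

\begin{lmm}\label{Toeplitz}
1) No $y_j$ equals $1$. \quad 2) At least $\nu$ of the $y_j$ exceed $1$. \quad 3) $\prod_{y_j>1}y_j\le R^{2n\nu}$.
\end{lmm}
{\bf Proof.} 1. Let $Z$ be the reversal $p(x)\to p^\dagger(x):=x^{n-1}p(1/x)$. The matrix $TZ$ is symmetric and its square is $TT^t$.
If some $y_j=1$, then $TZ$ has an eigenvalue $\pm1$. This means that $Q:=Pp\mp P^*p^\dagger$ is divisible by $x^n$ for some $p\ne0$ of degree less than $n$.
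But $x^{2n-1}Q(1/x)=\mp Q(x)$, so $Q=0$. Then $P^*$ divides $p$, which is impossible.

2. Write $P/P^*=f_-/f_+$ with the real Blaschke products
$$
f_-:=\prod_{|\alpha_j|<1}\frac{x-\alpha_j}{1-\bar\alpha_jx},\qquad f_+:=\prod_{|\alpha_j|>1}\frac{1-\bar\alpha_jx}{x-\alpha_j}.
$$
Multiplication by $f_\pm$ preserves the $\ell^2$ norm of the sequence of Taylor coefficients. So the matrices $G_\pm:=T(f_\pm)$ are contractions, and $T=G_-G_+^{-1}$.
The quadratic form $\|p\|^2-\|G_-p\|^2$ is the squared norm of the tail of $f_-p$ that starts at $x^n$. This tail equals $x^nq(x)/\prod_{|\alpha_j|<1}(1-\bar\alpha_jx)$,
where the polynomial $q$ has degree less than $n-\nu$ and depends linearly on $p$. Hence $I-G_-^tG_-$ has rank at most $n-\nu$. Now
$$
G_+^t(I-T^tT)G_+=G_+^tG_+-G_-^tG_-\le I-G_-^tG_-,
$$
so at most $n-\nu$ of the $y_j$ are less than $1$. In view of 1), the others exceed $1$.

3. Since $\|G_-\|\le1$, the ordered singular values of $T$ do not exceed those of $G_+^{-1}$. The latter are all at least $1$, and their product is
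$|f_+(0)|^{-n}=\mu(\alpha)^n\le R^{n\nu}$. ~~\bl

\subsection{An auxiliary function}
We finish by the method of auxiliary functions for totally real algebraic integers \cite{Sm2}. The characteristic polynomial $\chi$ of $T^tT$ is monic,
has integer coefficients, and $\chi(0)=\pm1$. So $\chi(2)$ is odd, while $\chi(1)\ne0$ by Lemma \ref{Toeplitz}. Therefore the function
$$
\Phi(y):=y\,|y-1|^{15}|y-2|^5
$$
satisfies $\prod_j\Phi(y_j)=|\chi(1)|^{15}|\chi(2)|^5\ge1$.

For $0<y<1$ we have $\Phi(y)\le32\,y\,e^{-35y/2}\le64/(35e)<1$. For $y>1$ put $z:=(y-1)/y^2\in(0,1/4]$. Then $1-4z=(y-2)^2/y^2$ and
$$
\Phi(y)=y^{36}\bigl(z^6(1-4z)\bigr)^{5/2}\le y^{36}\lambda^{5/2},\qquad\lambda:=\frac{3^6}{7\cdot14^6}<\frac1{72300},
$$
the maximum being attained at $z=3/14$. Parts 2) and 3) of Lemma \ref{Toeplitz} now give $1\le R^{72n\nu}\lambda^{5\nu/2}$, that is
$$
R^n\ge\lambda^{-5/144}>72300^{5/144}=1.4747\dots
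$$
Together with Theorem \ref{Main} this proves Theorem \ref{All}. ~~\bl

\begin{xmpl}\label{Limit}
For $P=x^3+x^2-1$ we have $P/P^*\equiv x-1\pmod{x^3}$, and the singular values of $T$ are $2\cos(j\pi/7)$, $j=1,2,3$.
Part 3) of Lemma \ref{Toeplitz} gives only $R^3\ge1.498\dots$ here, against the true value $1.524\dots$
So a better auxiliary function alone cannot yield the conjectured constant.
\end{xmpl}

\section{Conclusion}
Cutting and gluing width functions bounds the capacity of the graph of a hyperelliptic curve by a sum of costs, one for each edge of a star through its branch points.
For Dimitrov's curve this proves the Lind--Boyd inequality for all reciprocal algebraic integers. The best constant in the Schinzel--Zassenhaus problem
is now known to lie between $1.474$ and $\theta^{3/2}=1.524\dots$, and it is determined by nonreciprocal numbers alone.

Two questions remain open. One is the Lind--Boyd inequality for nonreciprocal numbers with more than two thirds of their conjugates outside the unit circle.
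The other is Boyd's conjecture on the nonreciprocity of extremal numbers in even degrees not divisible by $3$.
It would follow, by comparison with $2^{1/n}$, from Theorem \ref{Main} with a constant greater than $2$.

\begin{thebibliography}{99}\small
\bibitem{B} A.~B.~Bogatyrev, Combinatorial analysis of the period mapping: topology of 2D fibers, arXiv:1606.03397.
\bibitem{BBook} A.~B.~Bogatyrev, \emph{Extremal Polynomials and Riemann Surfaces}, Springer, 2012.
\bibitem{BG} A.~Bogatyrev, Q.~Gendron, The space of solvable Pell--Abel equations, arXiv:2306.00884.
\bibitem{Boyd} D.~W.~Boyd, The maximal modulus of an algebraic integer, Math. Comp. 45 (1985), 243--249.
\bibitem{Cas} J.~W.~S.~Cassels, On a problem of Schinzel and Zassenhaus, J. Math. Sci. 1 (1966), 1--8.
\bibitem{Cohn} A.~Cohn, \"Uber die Anzahl der Wurzeln einer algebraischen Gleichung in einem Kreise, Math. Z. 14 (1922), 110--148.
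\bibitem{Dim} V.~Dimitrov, A proof of the Schinzel--Zassenhaus conjecture on polynomials, arXiv:1912.12545.
\bibitem{Dob} E.~Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, Acta Arith. 34 (1979), 391--401.
\bibitem{Dub} A.~Dubickas, The maximal conjugate of a non-reciprocal algebraic integer, Lithuanian Math. J. 37 (1997), 129--133.
\bibitem{Dbn} V.~N.~Dubinin, On the change in harmonic measure under symmetrization, Mat. Sb. 124 (1984), 272--279.
\bibitem{NS} J.~Nuttall, S.~R.~Singh, Orthogonal polynomials and Pad\'e approximants associated with a system of arcs, J. Approx. Theory 21 (1977), 1--42.
\bibitem{Pol} G.~P\'olya, \"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe, Math. Ann. 99 (1928), 687--706.
\bibitem{Pri} I.~E.~Pritsker, House of algebraic integers symmetric about the unit circle, J. Number Theory 236 (2022), 388--403.
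\bibitem{RW} G.~Rhin, Q.~Wu, On the smallest value of the maximal modulus of an algebraic integer, Math. Comp. 76 (2007), 1025--1038.
\bibitem{SZ} A.~Schinzel, H.~Zassenhaus, A refinement of two theorems of Kronecker, Michigan Math. J. 12 (1965), 81--85.
\bibitem{Sm} C.~J.~Smyth, On the product of the conjugates outside the unit circle of an algebraic integer, Bull. London Math. Soc. 3 (1971), 169--175.
\bibitem{Sm2} C.~J.~Smyth, On the measure of totally real algebraic integers. II, Math. Comp. 37 (1981), 205--208.
\bibitem{St} H.~Stahl, Extremal domains associated with an analytic function. I, II, Complex Variables Theory Appl. 4 (1985), 311--338.
\end{thebibliography}

\end{document}
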